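\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\PP}{\mathbf{P}}

\title{The Planar Minimal Spanning Tree Is Not Conformally Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimal spanning tree of a planar lattice with independent uniform labels. We prove that its scaling limits, with free or wired boundary conditions, are not conformally invariant. The main estimate shows that the tree approaches a free boundary polynomially less often than the half-plane two-arm probability of critical percolation would allow. We also show that the limiting trees have no point of degree four, and that on the triangular lattice their paths have smaller dimension than the percolation backbone.
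\end{abstract}

\section{Introduction}
This paper concerns the large-scale geometry of the minimal spanning tree in two dimensions. Given distinct labels on the edges of a finite connected graph $G$, this tree $T(G)$ consists of the edges whose endpoints cannot be joined by a path with smaller labels. We consider two standard choices of labels.
\begin{itemize}
\item[(S)] On the square lattice, the edges carry independent uniform labels $U_e\in[0,1]$.
\item[(T)] On the triangular lattice, the sites carry independent uniform labels $U_v\in[0,1]$. The edge $\{u,v\}$ has label $(U_u\vee U_v,\,U_u\wedge U_v)$, and these pairs are ordered lexicographically.
\end{itemize}

Aizenman, Burchard, Newman and Wilson \cite{ABNW} constructed subsequential scaling limits of such trees and showed that their degrees are bounded. The strongest results known to us are due to Garban, Pete and Schramm.
\begin{thm*}[\cite{GPS}]
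In model (T), the minimal spanning tree of the plane has a scaling limit, which is invariant under translations, rotations and dilations. Its degrees are at most four, and its trunk has Hausdorff dimension at most $7/4$.
\end{thm*}
The limit of the \emph{uniform} spanning tree is conformally invariant \cite{LSW}. Simulations of Wilson \cite{Wilson} indicate that the limit of the minimal spanning tree is not, and this is conjectured in \cite{GPS}. To our knowledge no proof has been given. Our first result confirms the prediction for trees in a domain.

Let $D$ be the closed unit square in model (S), and the closed rhombus spanned by $1$ and $e^{i\pi/3}$ in model (T). Let $G_n$ be the part of the lattice of mesh $1/n$ contained in $D$, and let $\Gamma_n$ be the set of simple paths in $T(G_n)$. We give curves the uniform distance up to reparametrization, and compact sets of curves the associated Hausdorff distance. A \emph{free scaling limit} is a subsequential limit in law $\Gamma$ of $\Gamma_n$. A \emph{wired scaling limit} is defined in the same way, except that the boundary vertices of $G_n$ are identified before the tree is built, and $\Gamma_n$ is the set of branches joining a vertex to the boundary.

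We call $\Gamma$ \emph{conformally invariant} if $\phi(\Gamma)$ has the law of $\Gamma$ for every conformal automorphism $\phi$ of the interior of $D$, extended to a homeomorphism of $D$. Any conformally invariant family of trees indexed by domains has this property.

\begin{thm}\label{thm: main}
No free scaling limit of model (S) or (T), and no wired scaling limit of model (S), is conformally invariant. In particular, these limits differ from those of the uniform spanning tree.
\end{thm}

The proof uses an idea of Damron, Hanson and Sosoe \cite{DHS15,DHS16}, developed further in \cite{DHS21}. The lowest crossing of a box consists of three-arm points, so an arm probability bounds the length of the shortest crossing. They improve this bound by finding, on each of many scales around a point, an event of probability bounded below which provides a shortcut past that point.

We apply this idea to a path of the minimal spanning tree which approaches the boundary. Write $B_r=[-r,r]^2\cap\mathbb{Z}^2$ in lattice coordinates. Let $V(r,R)$ be the event that $T(G)$ contains a simple path which meets $B_r$ and has both endpoints outside $B_R$. In a half-plane, such a path has two nearly critical open arms, which suggests the bound $Cr/R$. Conformal invariance would force this order to be exact. Shortcuts show that it is not.

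\begin{thm}\label{thm: boundary}
In both models, there are $C,\delta>0$ with the following property. If $G$ is a finite connected subgraph of the upper half of the lattice which contains the upper half of $B_R$, then for $1\le r\le R$,
\begin{equation}\label{eqn: boundary}
\PP(V(r,R))\le C(r/R)^{1+\delta}.
\end{equation}
\end{thm}

The same argument applies away from the boundary. Let $\xi=0.35666\ldots$ be the exponent for two disjoint open arms on the triangular lattice, computed in \cite{NQSZ}. The percolation backbone has dimension $2-\xi$.
\begin{thm}\label{thm: bulk}
In model (T), there are $C,\delta>0$ such that for every finite connected subgraph $G\supset B_R$ and $1\le r\le R$,
\[
\PP(V(r,R))\le C(r/R)^{\xi+\delta}.
\]
\end{thm}

Our last result answers the question, left open in \cite{ABNW,GPS}, of whether four branches can meet at a point. Let $F(r,s)$ be the event that $T(G)$ contains a subtree with exactly four leaves, all outside $B_{8s}$, whose branching vertices lie in $B_s$ and within $\ell_\infty$ distance $r$ of each other.
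\begin{thm}\label{thm: degree}
In both models, there are $C,\delta>0$ such that for every finite connected subgraph $G\supset B_{8s}$ and $1\le r\le s$,
\[
\PP(F(r,s))\le C(r/s)^{\delta}.
\]
\end{thm}

In the sense of \cite{ABNW}, a scaling limit of the tree in the whole plane consists of the limits of its finite subtrees. The trunk is the union of the limiting paths with their ends removed.
\begin{cor}\label{cor: limit}
Almost surely, in any scaling limit of model (S) or (T) in the whole plane, no tree has four branches meeting at a point. In model (T), the trunk has Hausdorff dimension strictly less than $2-\xi<1.644$.
\end{cor}

\begin{remark}
Theorem \ref{thm: main} uses the boundary in an essential way. We do not decide whether the whole-plane limit is invariant under $z\mapsto 1/z$, and we do not treat the wired version of model (T).
\end{remark}

\subsection{Overview of the paper}
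In Section \ref{sec: shortcuts} we prove Theorems \ref{thm: boundary} and \ref{thm: bulk}. A shortcut on scale $s$ is a path of slightly subcritical labels around the origin, enclosing a region which cannot be crossed with such labels. The tree cannot pass through this region. The required level depends on $s$, and is chosen so that a shortcut has probability bounded below on every scale. Harris' inequality then separates the cost of avoiding all shortcuts from the cost of the two arms.

Theorem \ref{thm: main} is proved in Section \ref{sec: conformal}. If $\partial D$ is divided into $m$ arcs, then one of the $m$ tree paths joining their endpoints winds around a given point $z$. Conformal invariance would make the $m$ possibilities equally likely when the arcs have equal harmonic measure from $z$. For $z$ near $\partial D$, this contradicts \eqref{eqn: boundary}.

In Section \ref{sec: degree} we prove Theorem \ref{thm: degree}. The event that a given subtree belongs to $T(G)$ is increasing in the labels off that subtree. Given three branches, a fourth therefore costs at least as much as an open arm.

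\subsection{Notation}
We draw both lattices on $\mathbb{Z}^2$, the triangular one by adding the edges $\{(i,j+1),(i+1,j)\}$. Sets of vertices are identified with the subgraphs they induce. For integers $1\le a<b$, put
\[
A(a,b)=\{v: a\le |v|_\infty\le b\},\qquad H(a,b)=A(a,b)\cap(\mathbb{Z}\times\mathbb{Z}_{\ge0}).
\]
A \emph{radial crossing} of either set is a simple path in it which joins $\{|v|_\infty=a\}$ to $\{|v|_\infty=b\}$ and meets these two sets only at its endpoints. An \emph{arch} of $H(a,b)$ is a path in it joining the negative horizontal axis to the positive one. Every arch meets every radial crossing. Circuits in $A(a,b)$ are always assumed to surround the origin.

A path is \emph{$p$-open} if all its edges in model (S), or all its sites in model (T), have labels at most $p$. The critical level is $1/2$ in both cases. We use two elementary properties of the tree.
\begin{itemize}
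\item[(M1)] If $u$ and $v$ are joined by a $p$-open path in $G$, then the path between them in $T(G)$ is $p$-open.
\item[(M2)] If $G'$ is a connected subgraph of $G$, then every edge of $T(G)$ in $G'$ belongs to $T(G')$.
\end{itemize}
The first holds because Kruskal's algorithm, stopped at level $p$, has spanned every $p$-open cluster. The second is immediate from the definition.

Constants $c,C$ may change from line to line. They depend only on the parameters shown as subscripts.

\section{Shortcuts}\label{sec: shortcuts}

\subsection{Near-critical estimates}
We collect the facts from percolation that we need. They hold in both models.

\begin{prop}\label{prop: facts}
There are levels $p_\ell=1-q_\ell\in[1/2,1)$, for real $\ell\ge1$, with the following properties.
\begin{enumerate}
\item Let $s\ge\ell$ and let $Q$ be a rectangle with side lengths between $s$ and $20s$. For crossings in either direction,
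\begin{gather*}
\PP(Q\text{ has a $p_\ell$-open crossing})\ge 1-Ce^{-cs/\ell},\\
e^{-Cs/\ell}\le \PP(Q\text{ has a $q_\ell$-open crossing})\le Ce^{-cs/\ell}.
\end{gather*}
\item For $s\le\ell$, the annulus $A(s,2s)$ has a $p_\ell$-open radial crossing with probability at most $1-c$. Hence there is $\alpha\in(0,1]$ such that, for $a<b\le\ell$, the corresponding probability for $A(a,b)$ is at most $C(a/b)^\alpha$.
\item Let $K\ge2$ be an integer and $Ks\le\ell$. Replacing the level $1/2$ by $p_\ell$ or $q_\ell$ changes the probability that $H(s,Ks)$ has an open radial crossing by at most $C_K(s/\ell)^c$. The same holds for an open arch.
\item The probability that $H(a,b)$ has a $\frac12$-open radial crossing and no $\frac12$-open arch is at most $Ca/b$.
\end{enumerate}
\end{prop}

Here $p_\ell$ is a level whose correlation length is of order $\ell$. Items 1 and 2 express the Russo--Seymour--Welsh bounds below that length and exponential decay above it \cite{Kesten,Nolin}. Item 3 is the stability of crossing probabilities given by Russo's formula and Kesten's scaling relation; see \cite{Kesten,GPSnc} and \cite[Theorem 1.4]{DM}. Item 4 is the universal estimate for one open and one closed arm in a half-plane \cite[Theorem 24]{Nolin}, combined with quasimultiplicativity. None of these uses conformal invariance.

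By the usual gluing of rectangles, item 1 gives the same bounds for arches, circuits and radial crossings in annuli of bounded aspect ratio.

\subsection{The cost of avoiding shortcuts}
In this subsection and the next, $G$ is as in Theorem \ref{thm: boundary}.

\begin{lma}\label{lma: arch}
Suppose that $V(r,R)$ occurs, that $r<a<b\le R$, and that $H(a,b)$ has a $p$-open arch. Then there is a simple $p$-open path which meets $B_r$ and has both endpoints in $H(a,b)$.
\end{lma}
\begin{proof}
Take a path in the definition of $V(r,R)$ and split it at a vertex $v\in B_r$. Each half contains a radial crossing of $H(a,b)$, so it meets the arch. Choose one meeting point on each half. The tree path between these points contains $v$, and it is $p$-open by (M1).
\end{proof}

Pairs of open and closed circuits were already used to control the minimal spanning tree in \cite{ABNW}. We choose them at a subcritical level depending on the scale. This makes them compatible with open arms at the critical level, so their absence has an additional cost.

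\begin{prop}\label{prop: gain}
There are $C>0$ and $\delta_0\in(0,1]$ such that, for every event $W$ which is decreasing in the labels,
\[
\PP(V(r,R)\cap W)\le C(r/R)^{\delta_0}\,\PP(W)+C(r/R)^3 .
\]
\end{prop}
\begin{proof}
Let $M$ be a large integer, to be fixed below. For $j\ge1$ put $s_j=8^jMr$, and let $k$ be the number of indices with $6s_j\le R$. For $1\le j\le k$, set $q(j)=q_{s_j/M}$ and define
\begin{align*}
I_j&=\{H(s_j,2s_j)\text{ has no $q(j)$-open radial crossing}\},\\
O_j&=\{H(3s_j,6s_j)\text{ has a $q(j)$-open arch}\}.
\end{align*}
These $2k$ events depend on disjoint regions. We say that there is a \emph{shortcut} on scale $j$ if $I_j\cap O_j$ occurs. By Lemma \ref{lma: arch}, there is no shortcut on $V(r,R)$.

Item 1 of Proposition \ref{prop: facts} gives $\PP(I_j^c)\le Ce^{-cM}$. Fix $M$ so that this is at most $2^{-20}$. The same item then gives $\PP(O_j)\ge c_0$, for a constant $c_0>0$ which does not depend on $j$ or $r$. The set $J=\{j: I_j\text{ occurs}\}$ satisfies
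\begin{equation}\label{eqn: J}
\PP(\#J\le k/2)\le 2^k\,2^{-10k}=8^{-3k}.
\end{equation}

Let $\mathcal F$ be the $\sigma$-field generated by the labels in $\bigcup_{j\le k}H(s_j,2s_j)$. It determines $J$. Given $\mathcal F$, the event $W$ is decreasing in the remaining labels, and $\bigcap_{j\in J}O_j^c$ is increasing in them. By Harris' inequality,
\[
\PP(V(r,R)\cap W\mid\mathcal F)\le \PP\Big(W\cap\bigcap_{j\in J}O_j^c\;\Big|\;\mathcal F\Big)\le (1-c_0)^{\#J}\,\PP(W\mid\mathcal F).
\]
Taking expectations and using \eqref{eqn: J}, we obtain
\[
\PP(V(r,R)\cap W)\le(1-c_0)^{k/2}\,\PP(W)+8^{-3k}.
\]
Since $8^k\ge R/(48Mr)$, the proposition follows.
\end{proof}

\subsection{Two open arms in the half-plane}
Let $W_p(a,b)$ be the event that $H(a,b)$ has two vertex-disjoint $p$-open radial crossings. We estimate it by switching the color of one arm, as in \cite{ADA}. On the square lattice this involves a translation to the dual lattice, a device also used in \cite{RS}.

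\begin{lma}\label{lma: twoarm}
For every $\eta\in(0,1)$ and all integers $1\le a<\ell$,
\[
\PP(W_{p_\ell}(a,\ell))\le C_\eta(a/\ell)^{1-\eta}.
\]
\end{lma}
\begin{proof}
Let $K\ge8$ be a power of two, and write $p=p_\ell$, $q=q_\ell$. Denote by $X_p$ the event that $H(2s,Ks/2)$ has a $p$-open radial crossing, and by $Y_q$ the event that it has no $q$-open arch. We first show that
\begin{equation}\label{eqn: switch}
\PP(W_p(s,Ks))\le\PP(X_p\cap Y_q).
\end{equation}

Condition on the $p$-open radial crossing $\gamma$ of $H(s,Ks)$ which is closest to the negative axis, on the event that there is one. This event is contained in $X_p$. The labels of the sites strictly to the right of $\gamma$, or of the edges with an endpoint at such a site, remain independent and uniform. On $W_p(s,Ks)$, there is a $p$-open radial crossing strictly to the right of $\gamma$.

In model (T), replace $U_v$ by $1-U_v$ to the right of $\gamma$. This preserves the conditional law, and turns the second crossing into one whose labels exceed $q$. Such a crossing blocks every $q$-open arch of $H(2s,Ks/2)$.

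In model (S), let $e'$ denote the edge crossed by the dual edge $e+(\frac12,\frac12)$. The map $e\mapsto e'$ is injective, and $e'$ shares an endpoint with $e$. Hence, as $e$ ranges over the edges with both endpoints strictly to the right of $\gamma$, the variables $1-U_{e'}$ have the same conditional law as the $U_e$. The conditional probability of a second crossing is therefore that of a translated dual path which crosses only edges with labels exceeding $q$. This path lies in the open upper half-plane and runs from radius at most $s+\frac12$ to radius at least $Ks-\frac12$. It too blocks every $q$-open arch of $H(2s,Ks/2)$. This proves \eqref{eqn: switch}.

We have $X_{1/2}\subset X_p$ and $Y_{1/2}\subset Y_q$. For $Ks\le\ell$, items 3 and 4 of Proposition \ref{prop: facts} give
\begin{align*}
\PP(X_p\cap Y_q)&\le \PP(X_{1/2}\cap Y_{1/2})+\PP(X_p\setminus X_{1/2})+\PP(Y_q\setminus Y_{1/2})\\
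&\le C_1/K+C_K(s/\ell)^c,
\end{align*}
where $C_1$ does not depend on $K$. Choose $K$ so that $(C_1+1)/K\le(2K)^{-1+\eta}$. Then choose $\epsilon\in(0,1/K)$ so that $C_K\epsilon^c\le1/K$. For $s\le\epsilon\ell$, we find
\[
\PP(W_p(s,Ks))\le(2K)^{-1+\eta}.
\]
Apply this with $s=a(2K)^j$, for all $j\ge0$ such that $s\le\epsilon\ell$. The corresponding half-annuli are disjoint, so the lemma follows by independence.
\end{proof}

\subsection{Proofs of Theorems \ref{thm: boundary} and \ref{thm: bulk}}
\begin{proof}[Proof of Theorem \ref{thm: boundary}]
Put $\eta=\delta_0/4$, $\ell=\lfloor R(r/R)^\eta\rfloor$ and $s=\lfloor R/2\rfloor$. We may assume that $R/r$ is so large that $2r<\ell\le s$.

Except with probability $C\exp(-c(R/r)^\eta)$, there is a $p_\ell$-open arch in $H(s,2s)$. If this arch exists and $V(r,R)$ occurs, then the two halves of the path in Lemma \ref{lma: arch} show that $W=W_{p_\ell}(2r,\ell)$ occurs. This event is decreasing in the labels. Proposition \ref{prop: gain} and Lemma \ref{lma: twoarm} give
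\[
\PP(V(r,R))\le Ce^{-c(R/r)^\eta}+C(r/R)^{\delta_0+(1-\eta)^2}+C(r/R)^3 .
\]
Since $(1-\eta)^2\ge1-\delta_0/2$, we obtain \eqref{eqn: boundary} with $\delta=\delta_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: bulk}]
When $G\supset B_R$, Lemma \ref{lma: arch} and Proposition \ref{prop: gain} hold with the same proofs, with annuli and circuits in place of half-annuli and arches. Choose $\eta,\ell,s$ as above, and let $W$ be the event that $A(2r,\ell)$ has two disjoint $p_\ell$-open radial crossings.

Below the correlation length, arm probabilities are comparable to their critical values \cite[Theorem 27]{Nolin}. By the definition of $\xi$ and quasimultiplicativity, it follows that $\PP(W)\le C_\eta(r/\ell)^{\xi-\eta}$. The previous argument now gives the exponent
\[
\delta_0+(1-\eta)(\xi-\eta)\ge\xi+\delta_0/2. \qedhere
\]
\end{proof}

\section{Failure of conformal invariance}\label{sec: conformal}
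In this section we prove Theorem \ref{thm: main}. Suppose that a scaling limit $\Gamma$ is conformally invariant. By Skorokhod's theorem, we may assume that $\Gamma_n\to\Gamma$ almost surely along a subsequence, to which $n$ is restricted from now on.

Let $x$ be the midpoint of the bottom side of $D$, and put $z=x+i\rho$ for small $\rho>0$. The middle third of the top side has harmonic measure at least $c\rho$ from $z$. It therefore contains a closed arc $I_0$ of harmonic measure exactly $1/m$, for an integer $m$ with
\begin{equation}\label{eqn: m}
3\le m\le C/\rho .
\end{equation}
Let $\phi$ be the conformal automorphism with $\phi(z)=z$ and $\phi'(z)=e^{2\pi i/m}$. The arcs $I_j=\phi^j(I_0)$, for $j\in\mathbb{Z}/m\mathbb{Z}$, cover $\partial D$ and have disjoint interiors.

For each boundary condition, we will define events $E_j$ such that one of them always occurs, and such that $E_j$ occurs for $\Gamma$ exactly when $E_0$ occurs for $\phi^{-j}(\Gamma)$. Invariance and \eqref{eqn: m} then give
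\begin{equation}\label{eqn: lower}
\PP(E_0)\ge1/m\ge c\rho .
\end{equation}
On the other hand, we will deduce from Theorem \ref{thm: boundary} that
\begin{equation}\label{eqn: upper}
\PP(E_0)\le C\rho^{1+\delta}.
\end{equation}
For small $\rho$ these are contradictory.

\subsection{Free boundary conditions}
Let $a_j,a_{j+1}$ be the endpoints of $I_j$ in counterclockwise order, and let $\sigma_j$ be the image under $\phi^j$ of the segment from $z$ to $x$. Define
\[
E_j=\{\Gamma\text{ contains a curve from $a_j$ to $a_{j+1}$ which meets }\sigma_j\}.
\]

\begin{lma}
Almost surely, at least one of the events $E_j$ occurs.
\end{lma}
\begin{proof}
Let $a_j^n$ be a vertex of $G_n$ on $\partial D$ nearest to $a_j$. Let $\gamma_j^n$ be the tree path, and $I_j^n$ the counterclockwise boundary arc, from $a_j^n$ to $a_{j+1}^n$. We claim that for large $n$, there is $j$ such that $\gamma_j^n$ meets $\sigma_j$. This is clear if one of the paths contains $z$, so suppose that none does.

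The concatenation of the $\gamma_j^n$ is a closed walk in a tree, so its winding number around $z$ is zero. The concatenation of the $I_j^n$ has winding number one. Hence, for some $j$, the loop formed by $I_j^n$ and the reversal of $\gamma_j^n$ has nonzero winding number around $z$. The curve $\sigma_j$ meets $\partial D$ only at $\phi^j(x)$, which is not in $I_j^n$ for large $n$. If $\sigma_j$ missed $\gamma_j^n$, it would join $z$ to the exterior of $D$ without meeting the loop. This is impossible, and the claim follows.

The same $j$ occurs for infinitely many $n$. Since $\Gamma$ is compact and $\Gamma_n\to\Gamma$, a subsequence of the corresponding paths converges to an element of $\Gamma$. This curve joins $a_j$ to $a_{j+1}$ and meets the closed set $\sigma_j$.
\end{proof}

This proves \eqref{eqn: lower}. On $E_0$, for all large $n$, the tree $T(G_n)$ contains a path which passes within distance $2\rho$ of $x$ and has both endpoints near the top side. In lattice coordinates centered at a boundary vertex nearest to $x$, the event $V(\lceil5\rho n\rceil,\lfloor n/4\rfloor)$ therefore occurs. Fatou's lemma and Theorem \ref{thm: boundary} give \eqref{eqn: upper}.

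\subsection{Wired boundary conditions}
We now work in model (S), and define
\[
E_j=\{\Gamma\text{ contains a curve from $z$ to a point of }I_j\}.
\]
The branch from a vertex nearest to $z$ ends on $\partial D$. By compactness, some $E_j$ occurs, so \eqref{eqn: lower} holds.

The planar dual of the wired graph is the grid $G_n^*$ formed by the faces of $G_n$, with free boundary. The edges of $G_n^*$ which do not cross the wired tree form the minimal spanning tree $T(G_n^*)$ for the labels $1-U_e$. Theorem \ref{thm: boundary} applies to this tree.

On $E_0$, for all large $n$, there is a branch which starts at an interior vertex $v$ within distance $2\rho$ of $x$, and whose last edge $e$ ends on the top side. Removing $e$ detaches a subtree $T_e$ which contains $v$ and no boundary vertex. Consider the edges of $G_n$ with exactly one endpoint in $T_e$. Their duals form a circuit, consisting of $e^*$ and of the path $\pi^*$ in $T(G_n^*)$ between the endpoints of $e^*$.

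The vertical segment from $v$ to the bottom side leaves $T_e$ and does not contain $e$, so it is crossed by $\pi^*$. Thus $\pi^*$ passes within distance $3\rho$ of $x$, while both its endpoints are next to the top side. The event $V(\lceil5\rho n\rceil,\lfloor n/4\rfloor)$ occurs for $T(G_n^*)$, in coordinates centered at a dual vertex nearest to $x$. As before, this gives \eqref{eqn: upper}, and Theorem \ref{thm: main} is proved. \qed

\section{Points of degree four}\label{sec: degree}
In this section we prove Theorem \ref{thm: degree} and Corollary \ref{cor: limit}. With $\alpha$ as in Proposition \ref{prop: facts}, put
\[
m=\lceil(s/r)^{\alpha/14}\rceil,\qquad \ell=\lfloor s/m\rfloor,\qquad p=p_\ell .
\]
We may assume that $s/r$ is so large that $m\ge2$ and $\ell>2r+2$.

\subsection{A small set of terminals}
Let $\mathcal A=A(3s,8s)$, and let $N$ be the largest number of vertex-disjoint radial crossings of $\mathcal A$ contained in $T(\mathcal A)$. By Menger's theorem, some set $Y$ of $N$ vertices meets every radial crossing contained in $T(\mathcal A)$. We choose $Y$ by a fixed rule, so that it depends only on the labels in $\mathcal A$. By (M2), every path in $T(G)$ from $B_s$ to the complement of $B_{8s}$ meets $Y$.

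Let $\mathcal N$ be the event that $A(3s,4s)$ and $A(7s,8s)$ contain $p$-open circuits and $\mathcal A$ has a $p$-open radial crossing.

\begin{lma}\label{lma: terminals}
There is a constant $C_2$ such that, with $n_0=C_2m^2$,
\[
\PP(\mathcal N^c)+\PP(N>n_0)\le Cme^{-cm}.
\]
\end{lma}
\begin{proof}
Item 1 of Proposition \ref{prop: facts} gives $\PP(\mathcal N^c)\le Ce^{-cm}$. On $\mathcal N$, the two circuits are joined by a $p$-open path in $\mathcal A$. Each radial crossing in $T(\mathcal A)$ meets both circuits. By (M1), applied in $\mathcal A$, its portion between them is $p$-open. Hence $A(4s,7s)$ has $N$ disjoint $p$-open radial crossings.

Cover $\{|v|_\infty=5s\}$ by at most $C_2m$ boxes $y+B_\ell$ centered on this set. Each of the $N$ crossings contains a radial crossing of one of the annuli $y+A(\ell,2\ell)$. If $N>n_0$, then one of these annuli has more than $m$ disjoint $p$-open radial crossings. By item 2 and the van den Berg--Kesten inequality, this has probability at most $C_2m(1-c)^m$.
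\end{proof}

\subsection{The cost of a fourth branch}
Call a subtree $S$ of $G$ a \emph{tripod} if it has exactly three leaves and its branching vertex $v(S)$ lies in $B_s$. Let $Z_S$ be the event that there is a $p$-open path inside $v(S)+B_\ell$, vertex-disjoint from $S$, which joins $v(S)+B_{r+1}$ to the boundary of $v(S)+B_\ell$. By item 2 of Proposition \ref{prop: facts},
\begin{equation}\label{eqn: kappa}
\PP(Z_S)\le\kappa:=C(rm/s)^\alpha .
\end{equation}

\begin{lma}\label{lma: tripod}
On $F(r,s)\cap\mathcal N$, there is a tripod $S\subset T(G)$ with leaves in $Y$ for which $Z_S$ occurs.
\end{lma}
\begin{proof}
Take a subtree as in the definition of $F(r,s)$. It has four legs, each running from a leaf to the nearest branching vertex. Each leg meets $Y$. Choose a vertex of $Y$ on each of the first three legs, and let $S$ be the tripod they span. The fourth leg meets $S$ only at its branching vertex, which is within distance $r$ of $v(S)$.

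The first and fourth legs both meet the $p$-open circuit in $A(3s,4s)$. By (M1), the fourth leg is $p$-open from its branching vertex until it first meets this circuit. Since $v(S)+B_\ell\subset B_{2s}$, this portion reaches the boundary of $v(S)+B_\ell$. Removing its first vertex gives the required path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: degree}]
Fix a tripod $S$ with leaves $y_1,y_2,y_3$. Condition on all labels except those of the edges (in model (S)) or sites (in model (T)) of $B_{2s}$ which do not belong to $S$. The conditioning determines $N$ and $Y$.

The event $Z_S$ depends only on the remaining labels, and is decreasing in them. The event $\{S\subset T(G)\}$ is increasing in them. Indeed, raising these labels leaves the label of each edge $e\in S$ unchanged and lowers no other edge label, so it cannot create a path of smaller labels between the endpoints of $e$. Write $\mathcal Y$ for the event $\{N\le n_0,\ y_1,y_2,y_3\in Y\}$. Harris' inequality and \eqref{eqn: kappa} give
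\[
\PP(\mathcal Y,\ S\subset T(G),\ Z_S)\le\kappa\,\PP(\mathcal Y,\ S\subset T(G)).
\]

At most one tripod with given leaves is contained in $T(G)$. We sum first over tripods with these leaves, and then over the leaves. By Lemma \ref{lma: tripod},
\[
\PP(F(r,s),\ \mathcal N,\ N\le n_0)\le\kappa\sum_{y_1,y_2,y_3}\PP(N\le n_0,\ y_1,y_2,y_3\in Y)\le\kappa n_0^3 .
\]
Combining this with Lemma \ref{lma: terminals} and the choice of $m$, we obtain
\[
\PP(F(r,s))\le Cm^{6+\alpha}(r/s)^\alpha+Cme^{-cm}\le C(r/s)^{\alpha/2}. \qedhere
\]
\end{proof}

\subsection{Proof of Corollary \ref{cor: limit}}
The tree of the whole plane is the local limit of the trees of large boxes. The events $V(r,R)$ and $F(r,s)$ are witnessed by finitely many tree edges. By Fatou's lemma, Theorems \ref{thm: bulk} and \ref{thm: degree} therefore hold for this tree as well. Consider a scaling limit along a sequence of meshes $1/n$, realized as an almost sure limit. Fix a bounded region and $\epsilon>0$.

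Suppose that a limiting tree has four branches from a point $w$ of the region, each reaching distance greater than $\epsilon$ from $w$. Let $\rho>0$ be small compared with $\epsilon$. For all large $n$, the discrete tree contains a subtree with four leaves at distance greater than $\epsilon/2$ from $w$, whose branching vertices are within distance $\rho$ of $w$. Then one of at most $C_\epsilon$ translates of $F(\lceil5\rho n\rceil,\lfloor c\epsilon n\rfloor)$ occurs. By Fatou's lemma and Theorem \ref{thm: degree}, the probability of this is at most $C_\epsilon\rho^\delta$. Letting $\rho\to0$ shows that there is almost surely no such $w$.

In model (T), consider the points of the region which lie on a limiting path whose endpoints are both at distance greater than $\epsilon$ from them. By Fatou's lemma and Theorem \ref{thm: bulk}, the expected number of squares of a grid of side $\rho$ meeting this set is at most $C_\epsilon\rho^{-2+\xi+\delta}$. The set therefore has Hausdorff dimension at most $2-\xi-\delta$, almost surely.

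Both assertions follow on taking a countable union over regions and over $\epsilon$. \qed

\end{document}
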